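\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\def\R{\mathbb{R}} \def\w{\omega} \def\a{\alpha} \def\eps{\epsilon}
\def\fol{\mathcal{F}} \def\hor{\mathsf{h}} \def\ver{\mathsf{v}}
\def\wt{\widetilde} \def\CP{\mathbb{CP}}
\def\bn{\begin{enumerate}} \def\en{\end{enumerate}}

\begin{document}
\title[Symplectic packings of non--K\"ahler $4$--manifolds]{Construction of symplectic packings of non--K\"ahler $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed symplectic $4$--manifold which is neither rational nor ruled. We show that volume is the only obstruction to packing $X$ by balls if $X$ has a free symplectic circle action, or if it contains $b^+-1$ disjoint, homologically independent Lagrangian surfaces of positive genus. This answers a question of T.-J.~Li for all $4$--manifolds with a free circle action. It also solves the packing problem for symplectic sums, along any tree, of manifolds with $b^+=1$. For an arbitrary minimal $X$ we obtain each packing after a deformation of the symplectic form.
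\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(X,\w)$ be a closed symplectic $4$--manifold. We write $B(c)\subset\R^4$ for the closed ball of capacity $c=\pi r^2$. If $B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds symplectically in $X$, then comparing volumes gives
\begin{equation}\label{equ:vol} c_1^2+\dots+c_k^2<[\w]^2.\end{equation}
We say that $(X,\w)$ has \emph{unobstructed packings} if every finite collection of balls satisfying (\ref{equ:vol}) embeds. In that case the Gromov width of $X$ is $\sqrt{[\w]^2}$. The following theorem, proved in Section \ref{sec:const}, is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $(X,\w)$ be a closed symplectic $4$--manifold which is neither rational nor ruled. Suppose that one of the following holds:
\bn
\item $\w$ is invariant under a free circle action;
\item $X$ contains $b^+(X)-1$ disjoint, embedded, oriented Lagrangian surfaces of positive genus whose classes in $H_2(X;\R)$ are linearly independent.
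\en
Then $(X,\w)$ has unobstructed packings.
\end{theorem}

\begin{remark}
\bn
\item Li \cite[Section~3.3]{Li08} asked the following. Suppose that $b^+(X)>1$, that $a$ is a symplectic class, and that $c_1,\dots,c_k$ are non--zero with $\sum c_i^2<a^2$. Is $a-\sum c_ie_i$ a symplectic class on $X\#k\overline{\CP}{}^2$, where the $e_i$ are the exceptional classes? If $X$ has a free circle action, then by Friedl--Vidussi \cite{FV12,FV13} every symplectic class contains an invariant symplectic form. The signs of the $e_i$ can be changed by diffeomorphisms. Theorem \ref{thm:main} therefore gives the answer yes for all such $X$ and all $a$.
\item In case (1) the manifold $X$ is aspherical unless the orbit space is $S^1\times S^2$. So the theorem covers the Kodaira--Thurston manifold, and $S^1\times N$ for every other fibered $3$--manifold $N$, with any invariant form, rational or not.
\item For $b^+=1$ the conclusion is due to Biran \cite{Bi97} and Li--Liu \cite{LL01}. They use curves supplied by Seiberg--Witten wall crossing, which are not available for $b^+>1$. For linear tori and for hyperk\"ahler surfaces it is due to Latschev--McDuff--Schlenk \cite{LMS13} and Entov--Verbitsky \cite{EV16}, who deform an integrable complex structure. For general $X$ it is known that sufficiently many equal balls fill $X$, by Biran \cite{Bi99} and Buse--Hind--Opshtein \cite{BHO16}. Theorem \ref{thm:main} needs no complex structure and puts no bound on the size of a ball.
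\item The starting point is a device from \cite[Section~2]{FV12}. There curves in the orbit space are slid into the leaves of a closed $1$--form $\a$, and their dual classes are represented by Thom forms of the shape $\beta\wedge\a$. Such a form has zero wedge product with $\w$ and with itself, so arbitrarily large multiples of it are at our disposal. We use these multiples to manufacture substitutes for holomorphic $2$--forms.
\en
\end{remark}

Most known non--K\"ahler symplectic $4$--manifolds are built by the symplectic sum of Gompf \cite{Go95} and McCarthy--Wolfson \cite{MW94}. Suppose that each vertex $v$ of a finite tree carries a closed symplectic $4$--manifold $X_v$. Suppose that each edge carries a symplectic surface in each of the two adjacent manifolds, of equal genus and area and of opposite self--intersection, and that the surfaces in any one $X_v$ are disjoint. Summing along all these pairs gives a \emph{symplectic sum along a tree}. In Section \ref{sec:apps} we prove the next two theorems.

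\begin{theorem}\label{thm:sum}
A symplectic sum, along a tree, of manifolds with $b^+=1$ has unobstructed packings, unless it is rational or ruled.
\end{theorem}

\begin{theorem}\label{thm:deform}
Let $(X,\w)$ be any closed minimal symplectic $4$--manifold which is neither rational nor ruled, and let $c_1,\dots,c_k>0$ satisfy (\ref{equ:vol}). Then $\w$ can be joined through symplectic forms to a form $\w'$ of the same volume such that $B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds in $(X,\w')$.
\end{theorem}

\begin{remark}
\bn
\item The summands in Theorem \ref{thm:sum} may be rational or ruled. The theorem applies to the knot surgery manifolds $E(n)_K$ of \cite{FS98}, for $n\geq2$ and $K$ fibered. It also applies to twisted fiber sums of Lefschetz fibrations on blown--up ruled surfaces, which realize all finitely presented groups \cite{Ko09}.
\item In Theorem \ref{thm:deform} the class of $\w'$ may differ from that of $\w$. We do not answer Li's question for every $4$--manifold.
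\en
\end{remark}

\noindent\textbf{Convention.} Closed manifolds and surfaces are connected. `Rational or ruled' means a blow--up of $\CP^2$ or of an $S^2$--bundle over a surface, at zero or more points. Coefficients are real, and we identify $H_2$ with $H^2$ on a closed oriented $4$--manifold. The letter $C$ without a subscript denotes a constant which may change from line to line.

\section{Construction of packings}\label{sec:const}

\subsection{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

We first deduce the theorem from three lemmas, whose proofs occupy Sections \ref{sec:lag} to \ref{sec:decomp}. Put $a=[\w]$.

Let $J$ be an almost complex structure compatible with $\w$. By a \emph{complex line} we mean a bivector $\xi=u\wedge Ju$ with $\w(\xi)=1$. Let $P$ be a vector space of closed $2$--forms of dimension $b^+(X)-1$. We call $(J,P)$ an \emph{$\eps$--Hodge pair} if every non--zero $\sigma\in P$ satisfies
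\begin{equation}\label{equ:hodge} [\sigma]^2>0\qquad\mbox{and}\qquad |\sigma(\xi)|<\eps\sqrt{[\sigma]^2}\quad\mbox{for all complex lines }\xi.\end{equation}
The model is the space of real parts of holomorphic $2$--forms, which vanish on complex lines. By compactness, (\ref{equ:hodge}) survives a $C^0$--small change of $J$.

\begin{lemma}\label{lem:lag}
Under hypothesis (2) of Theorem \ref{thm:main} there is an $\eps$--Hodge pair for every $\eps>0$.
\end{lemma}

\begin{lemma}\label{lem:circle}
Under hypothesis (1) of Theorem \ref{thm:main} there is an $\eps$--Hodge pair for every $\eps>0$.
\end{lemma}

We may require in addition that $[\sigma]\cdot a=0$ for all $\sigma\in P$. Indeed, if $\xi,\xi'$ are orthogonal complex lines, then $\sigma\wedge\w=\frac12(\sigma(\xi)+\sigma(\xi'))\,\w^2$. Hence $s=[\sigma]\cdot a/a^2$ satisfies $|s|\leq\eps\sqrt{[\sigma]^2}$. If $\eps^2a^2\leq\frac12$, replacing each $\sigma$ by $\sigma-s\w$ gives a $3\eps$--Hodge pair orthogonal to $a$.

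Now let $Y$ be any closed symplectic $4$--manifold with a compatible almost complex structure. A \emph{positive cycle} is a closed current of the form
\[ T(\psi)=\int\psi(\xi)\,dm(x,\xi),\]
where $m$ is a finite measure on the bundle of complex lines of $Y$. A non--zero positive cycle pairs positively with the symplectic class. We use Sullivan's theorem \cite[Theorem~I.7]{Su76}, of which \cite[Lemma~2.2]{FV12} is the counterpart for a foliation:
\bn
\item[(S)] The classes of positive cycles form a closed convex cone $\mathcal C$. A class contains a closed form which is positive on all complex lines if and only if it is positive on $\mathcal C\setminus\{0\}$.
\en
Such forms are symplectic, and they are said to \emph{tame} the almost complex structure.

\begin{lemma}\label{lem:decomp}
Every positive cycle on $Y$ is a sum $T'+\sum_j m_jC_j$, at most countable and convergent in mass. Here $T'$ is a positive cycle with $[T']^2\geq0$, the $m_j$ are positive, and the $C_j$ are irreducible pseudoholomorphic curves with $C_j^2<0$.
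\end{lemma}

We apply this on a blow--up. Start from any compatible $J$ on $X$. After a $C^0$--small change, $J$ is standard on $k$ disjoint small closed Darboux balls. Let $\pi:(\wt X,\wt J)\to(X,J)$ be the complex blow--up at their centers, with exceptional spheres $E_i$ in classes $e_i$. The map $\pi$ is pseudoholomorphic. For small $\delta>0$ the symplectic blow--up gives a form $\wt\w_0$ in the class $a-\delta\sum e_i$ which is compatible with $\wt J$ and equals $\pi^*\w$ away from the balls. We will use blowing down in families, see \cite[Section~2.1]{MP94} and \cite[Section~7.1]{MS17}:
\bn
\item[(B)] Let $\wt\w_s$, $s\in[0,1]$, be a smooth path of symplectic forms starting at $\wt\w_0$, positive on each $E_i$, with classes $a_s-\sum c_i(s)e_i$. Then there is a smooth path of symplectic forms $\w_s$ on $X$ with $\w_0=\w$ and $[\w_s]=a_s$ such that $\bigsqcup B(c_i(s))$ embeds in $(X,\w_s)$.
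\en

\begin{claim}
Let $X$ be neither rational nor ruled. After a further small perturbation of $J$ outside the balls, every irreducible $\wt J$--curve of negative square is either some $E_i$ or an embedded sphere of square $-1$ disjoint from all the $E_i$.
\end{claim}

An irreducible curve $Z$ other than the $E_i$ cannot lie over the balls, where $\w$ is exact. So for a generic perturbation the index $2(g-1+c_1(Z))$ of its normalization, of genus $g$, is non--negative (see \cite{We18}). The adjunction inequality gives $Z^2\geq c_1(Z)+2g-2\geq g-1$. If $Z^2<0$ then equality holds and $Z$ is an embedded sphere of square $-1$. By McDuff \cite{Mc92}, a closed symplectic $4$--manifold in which two symplectic $(-1)$--spheres have positive intersection number is rational or ruled, and this property passes to blow--downs. Hence $Z\cdot E_i=0$, and the claim follows from positivity of intersections.

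Now let $c=(c_1,\dots,c_k)$ satisfy (\ref{equ:vol}) and choose $\eps>0$ with
\[ \Lambda:=|c|\sqrt{1/a^2+\eps^2}<1.\]
Take an $\eps$--Hodge pair $(J,P)$ orthogonal to $a$, and make the above changes of $J$ so small that (\ref{equ:hodge}) persists.

\begin{claim}
The class $\wt a=a-\sum c_ie_i$ contains a form taming $\wt J$.
\end{claim}

By (S) it suffices to show that $\wt a$ is positive on each non--zero summand in Lemma \ref{lem:decomp}. We have $\wt a\cdot E_i=c_i>0$. Any other curve $Z$ of negative square misses the $E_i$, so $\wt a\cdot Z=\int_Z\pi^*\w>0$.

It remains to treat a positive cycle $T'\neq0$ with $[T']^2\geq0$. Write $[T']=t-\sum\nu_ie_i$ with $t\in H^2(X)$. As $\pi$ is pseudoholomorphic, we have $t\cdot a\geq0$, and (\ref{equ:hodge}) gives
\[ |t\cdot[\sigma]|\leq\eps\sqrt{[\sigma]^2}\;(t\cdot a)\qquad\mbox{for all }\sigma\in P.\]
The classes of $P$ and $a$ span a maximal positive definite subspace of $H^2(X)$. Projecting $t$ to it we find
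\[ |\nu|^2\leq t^2\leq\big(1/a^2+\eps^2\big)(t\cdot a)^2.\]
If $t\cdot a=0$, then $\nu=0$ and $T'(\wt\w_0)=0$, which is impossible. Therefore
\[ \wt a\cdot[T']=t\cdot a-\sum c_i\nu_i\geq(1-\Lambda)\,t\cdot a>0,\]
and the claim is proved.

Join $\wt\w_0$ to this taming form by a straight segment. All forms on the segment tame $\wt J$, so (B) applies with $a_s=a$. By Moser's theorem $(X,\w_1)$ is symplectomorphic to $(X,\w)$. This proves Theorem \ref{thm:main}.

\subsection{Proof of Lemma \ref{lem:lag}}\label{sec:lag}

Let $L_1,\dots,L_n$, with $n=b^+(X)-1$, be the Lagrangian surfaces. Give each a metric of constant curvature $-\kappa$, where $\kappa=0$ for a torus and $\kappa=1$ otherwise. Identify disjoint neighborhoods $U_j$ of the $L_j$ with disc cotangent bundles of some radius $r_0\leq1$.

The Levi--Civita connection splits $TU_j$ into horizontal and vertical Lagrangian subbundles. Both inherit a metric and an orientation from $L_j$, and we denote their area forms by $\hor$ and $\ver$. In suitable linear coordinates on any one tangent space,
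\[ \w=dp_1\wedge dq_1+dp_2\wedge dq_2,\qquad\hor=dq_1\wedge dq_2,\qquad\ver=dp_1\wedge dp_2.\]
In particular $\w^2=-2\,\hor\wedge\ver$. For a positive function $\lambda$, the metric $\lambda^{-1}|dq|^2+\lambda|dp|^2$ defines a compatible almost complex structure $J_\lambda$. (For a torus and constant $\lambda$ this is the usual semi--flat structure.) The form
\[ \hor-\lambda^2\ver=\mathrm{Re}\big((dq_1-i\lambda\,dp_1)\wedge(dq_2-i\lambda\,dp_2)\big)\]
vanishes on the complex lines of $J_\lambda$, and $\ver$ has norm $1/\lambda$.

Let $r$ be the radius in the fibers and let $\eta$ be the angular connection form. Then $\ver=r\,dr\wedge\eta$ and $d\eta=\kappa\hor$. Pick a smooth non--increasing function $f(r)$ which equals $1$ near $0$ and $0$ near $r_0$, and put $F(r)=\int_r^{r_0}f(s)s\,ds$. Note that $0\leq F\leq f$. The form
\[ \Phi_j=f\,\ver-\kappa F\,\hor\]
is smooth and supported in the interior of $U_j$. It equals $-d(F\eta)$ away from $L_j$, so it is closed. Up to a constant factor it is a Thom form of $L_j$.

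Since the $[L_j]$ are independent, there are closed $2$--forms $\tau_j$ on $X$ with $\tau_j=\hor$ on $U_j$ and $\tau_j=0$ on $U_l$ for $l\neq j$. Fix a compatible almost complex structure on $X$ which equals $J_1$ on each $U_j$. Given $R>0$, replace it on $U_j$ by $J_\lambda$, where
\[ \lambda^2=\frac{1+Rf}{1+R\kappa F}\geq1.\]
The result $J$ is smooth since $\lambda=1$ near $\partial U_j$. Put $\sigma_j=\tau_j-R\,\Phi_j$. On $U_j$ we have
\[ \sigma_j=(1+R\kappa F)(\hor-\lambda^2\ver)+\ver,\qquad \sigma_j\wedge\sigma_j=Rf(1+R\kappa F)\,\w^2.\]
So $|\sigma_j(\xi)|\leq1$ for complex lines $\xi$ in $U_j$. The form $\sigma_j$ vanishes on the other $U_l$. Outside all these neighborhoods, neither $J$ nor $\sigma_j$ depends on $R$. Hence there are constants $C,C'>0$, independent of $R$, such that $\sigma=\sum x_j\sigma_j$ satisfies
\[ |\sigma(\xi)|\leq C|x|,\qquad[\sigma]^2\geq(C'R-C)|x|^2.\]
For large $R$, the span of the $\sigma_j$ forms an $\eps$--Hodge pair with $J$.\qed

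\subsection{Proof of Lemma \ref{lem:circle}}\label{sec:circle}

Let $N$ be the orbit space, $e\in H^2(N)$ the Euler class and $\eta$ a connection form. We do not distinguish forms on $N$ from their pull--backs. As $\w$ is invariant, we can write
\[ \w=\Omega+\a\wedge\eta\]
with forms $\a,\Omega$ on $N$. Here $\a$ is closed and $\Omega\wedge\a$ is nowhere zero. Let $\fol$ be the foliation $\ker\a$, and let $v$ be the vector field with $\iota_v\Omega=0$ and $\a(v)=1$.

If $\a$ has rationally independent periods, then every closed curve in a leaf is null--homologous over $\R$, so such curves give no tori to which Lemma \ref{lem:lag} applies. We will use forms $\beta\wedge\a$ that are spread over all of $N$. We first need the following consequence of the sliding argument of \cite[Section~2.2]{FV12}.

\begin{lemma}\label{lem:slide}
Let $\phi_n$ be closed $1$--forms in a fixed class $x\in H^1(N)$ whose restrictions to $T\fol$ tend uniformly to zero. Then $x$ is a multiple of $[\a]$.
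\end{lemma}

\begin{proof}
The flow $F_s$ of $v$ preserves $\a$. Fix $z\in N$ and let $G_n(s)$ be the integral of $\phi_n$ along the flow line from $z$ to $F_s(z)$. Given a loop $\gamma:[0,1]\to N$ at $z$, put $A(t)=\int_0^t\gamma^*\a$ and $\ell=A(1)$. The path $t\mapsto F_{s+\ell-A(t)}(\gamma(t))$ lies in a leaf and runs from $F_{s+\ell}(z)$ to $F_s(z)$. Closed up by a flow segment, it is freely homotopic to $\gamma$. Therefore
\[ G_n(s+\ell)-G_n(s)\to x(\gamma),\]
uniformly for $s$ in compact sets. For any continuous function $G$ and any real $\ell_1,\ell_2$ we have
\[ \int_0^{\ell_2}\big(G(s+\ell_1)-G(s)\big)\,ds=\int_0^{\ell_1}\big(G(s+\ell_2)-G(s)\big)\,ds.\]
Apply this to $G_n$ and to the $\a$--periods of two loops $\gamma_1,\gamma_2$. In the limit we get $\ell_2\,x(\gamma_1)=\ell_1\,x(\gamma_2)$. Since $\a$ has no zeros it is not exact, so we can take $\ell_2\neq0$.
\end{proof}

Give the leaves a metric with area form $\Omega$, and let $*$ be its Hodge star. Declaring $v$ to be a unit normal gives a bundle--like metric for the Riemannian foliation $\fol$. In this situation \'Alvarez L\'opez and Kordyukov \cite{AK01} proved that the space of smooth leafwise forms is the orthogonal sum
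\[ (\ker d_\fol\cap\ker\delta_\fol)\oplus\overline{\mathrm{im}\,d_\fol}\oplus\overline{\mathrm{im}\,\delta_\fol},\]
with closures in the $C^\infty$--topology. Thus each $x\in H^1(N)$ determines a smooth leafwise $1$--form $h_x$, linear in $x$, with two properties. The forms $h_x$ and $*h_x$ are leafwise closed, and $h_x$ is a uniform limit of restrictions to $T\fol$ of representatives of $x$. We regard leafwise $1$--forms as forms on $N$ which vanish on $v$. Then $*h_x\wedge\a$ is a closed $2$--form on $N$.

Let $K\subset H^1(N)$ be the kernel of the cup product with $e$. By the Gysin sequence and Poincar\'e duality, $H^2(X)$ has dimension $2\dim K$, and the image of $H^2(N)$ is an isotropic subspace of dimension $\dim K$. So $b^+(X)=\dim K$. The class $[\a]$ is, up to a factor, the fiber integral of $a$, so it lies in $K$. Let $V\subset K$ be a complement to $\R[\a]$. By Lemma \ref{lem:slide},
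\[ |x|^2:=\int_X|h_x|^2\,\w^2\]
is positive definite on $V$.

Let $\delta>0$. For $x\in V$ choose a representative $\phi_x$ with $|\phi_x-h_x|\leq\delta|x|$ on $T\fol$, and a $2$--form $\zeta_x$ on $N$ with $d\zeta_x=\phi_x\wedge d\eta$. Working with a basis, we make both choices linear in $x$. For a constant $\lambda\geq1$ the form
\[ \sigma_x=\phi_x\wedge\eta+\zeta_x+\lambda\,{*h_x}\wedge\a\]
is closed. Let $\vartheta_1,\vartheta_2$ be a local oriented orthonormal coframe of the leaves, and put $\vartheta_3=\lambda^{1/2}\a$ and $\vartheta_4=\lambda^{-1/2}\eta$. Then $\w=\vartheta_1\wedge\vartheta_2+\vartheta_3\wedge\vartheta_4$. Let $J$ be the compatible structure for which the $\vartheta_i$ are orthonormal. We split $\sigma_x=\sigma_x'+\sigma_x''$, where
\[ \sigma_x'=\lambda^{1/2}(h_x\wedge\vartheta_4+{*h_x}\wedge\vartheta_3),\qquad\sigma_x''=(\phi_x-h_x)\wedge\eta+\zeta_x.\]

The form $\sigma'_x$ is pointwise a combination of $\vartheta_1\wedge\vartheta_4+\vartheta_2\wedge\vartheta_3$ and $\vartheta_2\wedge\vartheta_4-\vartheta_1\wedge\vartheta_3$, so it vanishes on complex lines. It satisfies $\int\sigma'_x\wedge\sigma'_x=\lambda|x|^2$ and $|\sigma_x'|\leq C\lambda^{1/2}|x|$. The norms of $\a\wedge\eta$ and $\zeta_x$ stay bounded as $\lambda\to\infty$. So $|\sigma''_x|\leq2\delta\lambda^{1/2}|x|$ once $\lambda$ is large in terms of $\delta$. For $\delta\leq1$ we conclude that
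\[ |\sigma_x(\xi)|\leq2\delta\lambda^{1/2}|x|,\qquad[\sigma_x]^2\geq(1-C\delta)\lambda|x|^2,\]
with $C$ independent of $\delta$ and $\lambda$. For small $\delta$, the space $\{\sigma_x\mid x\in V\}$ forms an $\eps$--Hodge pair with $J$.\qed

\subsection{Positive cycles and the Thom form of the diagonal}\label{sec:diag}

For integrable structures Lemma \ref{lem:decomp} follows from theorems of Siu \cite{Siu74} and Demailly \cite{De92}. The way we used it is modeled on the description of the K\"ahler cone by Buchdahl \cite{Bu99} and Lamari \cite{La99}. For almost complex structures, related questions are treated by Elkhadhra \cite{El10}, by Li--Zhang \cite{LZ15}, and in the preprint \cite{OA26} on Donaldson's tamed--to--compatible question. Our estimates may overlap with the last of these. We claim no priority for Lemma \ref{lem:decomp}, and we prove it in the form we need.

In this section and the next, $\w$ denotes the symplectic form of $Y$. Let $T$ be a positive cycle given by a measure $m$, and let $\mu$ be the projection of $m$ to $Y$. Wirtinger's inequality is an equality on complex lines. Differentiating it along the flow of a vector field $Z$ gives $\mathrm{div}_\xi Z=(d\iota_Z\w)(\xi)$. Since $T$ is closed,
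\begin{equation}\label{equ:stat}\int\mathrm{div}_\xi Z\,dm=0,\end{equation}
so $m$ is a stationary varifold. Let $\Pi_\xi$ and $\Pi_\xi^\perp$ be the projections onto the plane $\xi$ and onto its orthogonal complement, and put $d_x=d(x,\cdot)$. The monotonicity formula \cite{Al72,Si83} gives constants $C$ and $r_0$ such that for all $x\in Y$ and $r\leq r_0$,
\begin{equation}\label{equ:mono}\mu(B_r(x))\leq Cr^2,\qquad\int_{0<d_x(y)<r_0}\frac{|\Pi^\perp_\eta\nabla d_x|^2}{d_x^2}\,dm(y,\eta)\leq C.\end{equation}
It also shows that the density $\theta(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ exists at every point.

For nearby points $x,y$ we write $\tau$ for parallel transport from $y$ to $x$ along the short geodesic. Let $A_r$ be the set of pairs with $r/4\leq d(x,y)\leq r/2$.

\begin{lemma}\label{lem:diag}
\bn
\item If $T_1$ is a positive cycle whose density vanishes $\mu$--almost everywhere, then $[T]\cdot[T_1]\geq0$.
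\item For small $r$ we have $\iint_{A_r}|\xi-\tau\eta|^2\,dm(x,\xi)\,dm(y,\eta)\leq Cr^4$.
\en
\end{lemma}

\begin{proof}
Let $\Psi$ be Chern's global angular form \cite{Ch44} on $TY$ minus the zero section. It is invariant under dilations, and $-d\Psi$ is the pull--back of the Euler form. With respect to the Levi--Civita splitting, $\Psi$ is the sum of two terms. One is the normalized vertical volume form of the unit spheres. The other is a curvature term of vertical degree one.

Pick a non--decreasing function $\chi$ with $\chi=-1$ near $0$, $\chi=0$ near $[1,\infty)$ and $\chi'>0$ on $[\frac14,\frac12]$. Then $\Theta_r=d(\chi(|v|/r)\Psi)$ is a Thom form supported in $\{|v|<r\}$, and
\[ \Theta_r=r^{-4}\rho(|v|/r)\,\mathrm{vol}+O(r^{-2}),\qquad\rho(s)=\frac{\chi'(s)}{2\pi^2s^3},\]
where $\mathrm{vol}$ is the vertical volume form. We pull it back by $(x,y)\mapsto v=\exp_x^{-1}y$ to get a Thom form of the diagonal in $Y\times Y$.

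By the Jacobi equation, the vertical part of the derivative of this map sends $(u,w)$ to $\tau w-u+O(r^2)(|u|+|w|)$. So for complex lines $\xi$ at $x$ and $\eta$ at $y$,
\[ \mathrm{vol}(\xi\times\eta)=\xi\wedge\tau\eta+O(r^2).\]
Put $D=\xi-\tau\eta$ and split it into self--dual and anti--self--dual parts $D^\pm$. Both $\xi$ and $\tau\eta$ are decomposable, hence
\[ \xi\wedge\tau\eta=-\tfrac12D\wedge D=\tfrac12|D|^2-|D^+|^2.\]
The self--dual part of any complex line is the metric dual of $\w/2$. Thus $|D^+|=O(r)$. Let $m_1,\mu_1$ be the measures of a positive cycle $T_1$. Evaluating $T\times T_1$ on the Thom form gives
\begin{align*} [T]\cdot[T_1]={}&\frac1{2r^4}\iint\rho\big(d(x,y)/r\big)\,|\xi-\tau\eta|^2\,dm\,dm_1\\ &+O\Big(\int r^{-2}\mu_1(B_r(x))\,d\mu(x)\Big).\end{align*}
The first term is non--negative. In case (1) the error tends to zero by (\ref{equ:mono}) and dominated convergence. For (2) take $T_1=T$; the error is bounded, and $\rho$ is positive on $[\frac14,\frac12]$.
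\end{proof}

\subsection{Proof of Lemma \ref{lem:decomp}}\label{sec:decomp}

We keep the notation of Section \ref{sec:diag}.

\begin{claim}
For every bounded Borel function $f$ on $\R$ the current $f(\theta)T$ is closed.
\end{claim}

Let $g$ be a smooth non--increasing function which is a positive constant on $[0,\frac14]$ and zero on $[\frac12,\infty)$. We normalize it by $\int_{\R^2}g(|z|)\,dz=1$. The functions
\[ \theta_r(x)=r^{-2}\int g\big(d(x,y)/r\big)\,d\mu(y)\]
are smooth and uniformly bounded, and they converge pointwise to $\theta$. Let $u=\tau\nabla d_x(y)$, which is the unit vector at $x$ pointing towards $y$. Then
\[ \nabla\theta_r(x)=-r^{-3}\int g'(d_x/r)\,u\;dm(y,\eta).\]
Extend a unit vector at $x$ to a field $U$ by parallel transport along radial geodesics, so that $|\nabla U|=O(d_x)$. Applying (\ref{equ:stat}) to all the fields $g(d_x/r)U$ and using (\ref{equ:mono}) we get
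\[ r^{-3}\int g'(d_x/r)\,\Pi_{\tau\eta}u\;dm(y,\eta)=O(r).\]
So up to $O(r)$ we may replace $u$ by $\Pi^\perp_{\tau\eta}u$ in the formula for $\nabla\theta_r$. The operator $\Pi_\xi\Pi^\perp_{\tau\eta}$ has norm at most $C|\xi-\tau\eta|$. The Cauchy--Schwarz inequality now gives
\begin{align*}\int|\Pi_\xi\nabla\theta_r|\,dm\leq{}&C\Big(\iint_{A_r}\frac{|\xi-\tau\eta|^2}{r^4}\,dm\,dm\Big)^{1/2}\\&\cdot\Big(\iint_{A_r}\frac{|\Pi_\eta^\perp\nabla d_x|^2}{d_x^2}\,dm\,dm\Big)^{1/2}+O(r).\end{align*}
The first factor is bounded by Lemma \ref{lem:diag}(2). The second tends to zero, since by (\ref{equ:mono}) its integrand is integrable over $\{0<d(x,y)<r_0\}$. For smooth $f$ and a $1$--form $\psi$ it follows that
\[ T\big(f(\theta_r)\,d\psi\big)=-T\big(f'(\theta_r)\,d\theta_r\wedge\psi\big)\longrightarrow0.\]
Hence the push--forward under $\theta$ of the signed measure $d\psi(\xi)\,m$ annihilates all smooth functions. It is therefore zero, which is the claim.

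Let $I$ be one of the intervals $[1,\infty)$ or $[\frac1{n+1},\frac1n)$, $n\geq1$. By the claim, $S=\theta^{-1}1_I(\theta)T$ is a positive cycle. By the Lebesgue--Besicovitch differentiation theorem its density equals $1$ almost everywhere with respect to its own mass. Allard's theorem \cite{Al72,Si83} says that a stationary varifold whose density is positive almost everywhere is rectifiable. So $S$ is an integral cycle whose oriented tangent planes are complex lines. By Rivi\`ere--Tian \cite{RT09}, such a cycle in a closed almost K\"ahler manifold is the current of integration over a finite union of closed pseudoholomorphic curves.

The current $\theta S=1_I(\theta)T$ is also closed. So $\theta$ is almost everywhere constant on each irreducible component, since the component stays connected when finitely many points are removed. Summing over the intervals $I$ we obtain
\[ T=T_0+\sum_jm_jC_j,\qquad T_0=1_{\{0\}}(\theta)\,T,\]
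with distinct irreducible curves $C_j$ and $m_j>0$.

Let $T_1$ be the sum of the terms $m_jC_j$ with $C_j^2\geq0$. Then $[T_1]^2\geq0$ by positivity of intersections. The densities of $T_0$ and $T_1$ are at most $\theta$, which vanishes almost everywhere for the mass of $T_0$. So Lemma \ref{lem:diag}(1) gives $[T_0]^2\geq0$ and $[T_0]\cdot[T_1]\geq0$. The cycle $T'=T_0+T_1$ is as required.\qed

\section{Proofs of Theorems \ref{thm:sum} and \ref{thm:deform}}\label{sec:apps}

Theorem \ref{thm:sum} follows from Theorem \ref{thm:main} and the next proposition.

\begin{proposition}\label{prop:rim}
Let $X$ be a symplectic sum, along a tree, of manifolds $X_v$ with $b^+(X_v)=1$. Then $X$ contains $b^+(X)-1$ disjoint Lagrangian tori with linearly independent classes.
\end{proposition}

\begin{proof}
For each edge $e$, with surface $\Sigma_e$, the sum contains a neck $Y_e\times(-\delta,\delta)$. Here $Y_e\to\Sigma_e$ is a circle bundle whose fibers are the characteristics of every level $Y_e\times\{s\}$. The preimage in any level of a simple closed curve in $\Sigma_e$ is therefore a Lagrangian torus. Finitely many of these tori can be made disjoint by placing them at different levels. Their classes span an isotropic subspace $W\subset H^2(X)$, and we must show that $\dim W=b^+(X)-1$.

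The largest dimension of a positive definite subspace of $W^\perp$ is $b^+(X)-\dim W$. It is at least one since $[\w]\in W^\perp$. So it suffices to show that $W^\perp$ contains no positive definite plane.

Let $X_0$ be the union of the $X_v$ glued along the surfaces $\Sigma_e$. It is obtained from $X$ by collapsing the circle fibers in one level of each neck. If $x\in W^\perp$, then the fiber integral of $x|_{Y_e}$ vanishes. By the Gysin sequence $x|_{Y_e}$ is pulled back from $\Sigma_e$, and by the Mayer--Vietoris sequence $x$ is pulled back from $X_0$. Choose such a lift linearly in $x$ and restrict it to the $X_v$. This gives a linear map
\[ W^\perp\to H:=\bigoplus_vH^2(X_v)\]
which preserves squares.

For an edge $e$ let $n_e\in H$ be the difference of the classes of the two copies of $\Sigma_e$. The image of our map is orthogonal to all the $n_e$. The $n_e$ span an isotropic subspace, because the two copies have opposite self--intersections and different edges carry disjoint surfaces. They are also independent. Indeed, the edges occurring in a non--trivial relation form a forest, and at a leaf of that forest the relation would make a symplectic surface null--homologous. If the tree has $q$ vertices, then $H$ has positive index $q$ and there are $q-1$ edges. So the orthogonal complement of the $n_e$ has positive index one.
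\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
Start from any compatible $J$ and form $(\wt X,\wt J,\wt\w_0)$ as in Section \ref{sec:outline}, so that the first claim there holds. As $X$ is minimal, the $E_i$ are the only irreducible curves of negative square. Let $H^+\subset H^2(X)$ be a maximal positive definite subspace containing $a=[\w]$. Put $R=\sqrt{a^2}>|c|$ and
\[ \mathcal B=\Big\{u-\sum c_ie_i\;\Big|\;u\in H^+,\ u^2\leq R^2\Big\}.\]

Suppose that no class in $\mathcal B$ contains a form taming $\wt J$. Then a hyperplane separates $\mathcal B$ from the open convex cone of taming classes. By (S) there is a positive cycle $T\neq0$ which is non--positive on $\mathcal B$. By Lemma \ref{lem:decomp} we have $T=T'+\sum m_iE_i$ with $m_i\geq0$ and $[T']^2\geq0$. Write $[T']=t-\sum\nu_ie_i$ and let $t^+$ be the projection of $t$ to $H^+$. Then $|\nu|\leq|t^+|$. Maximizing over $\mathcal B$ gives
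\[ R\,|t^+|+\sum m_ic_i\leq\sum c_i\nu_i\leq|c|\,|t^+|.\]
Hence $t^+$, $\nu$ and all the $m_i$ vanish. But then $T(\wt\w_0)=0$, a contradiction.

So some class $u-\sum c_ie_i$ in $\mathcal B$ contains a taming form. Apply (B) to the segment from $\wt\w_0$ to this form. We get a path of symplectic forms from $\w$ to a form $\w_1$ which admits the balls and has $[\w_1]^2=u^2\leq a^2$. Multiplying $\w_1$ by a constant which is at least $1$ gives $\w'$.
\end{proof}

In Theorem \ref{thm:deform} the class moves only inside $H^+$, and Hodge pairs serve to stop this motion. They control all positive cycles, which is more than the packing problem asks for. This leads us to expect the packing form of Li's question to have a positive answer in general.

\begin{conjecture}
Every closed symplectic $4$--manifold which is neither rational nor ruled has unobstructed packings.
\end{conjecture}

\end{document}
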